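# Planar Multiway Cut without Terminals: Minimum $k$-Cut in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimum $k$-Cut is the variant of Multiway Cut in which no terminals are prescribed. On planar graphs, Multiway Cut is W[1]-hard in the number of terminals [Marx, ICALP 2012], and takes $n^{O(\sqrt f)}$ time when a fixed number $f$ of faces covers them [Pandey, van Leeuwen]. We prove that without terminals the exponent disappears: a minimum $k$-cut of a planar graph with arbitrary nonnegative edge weights can be found deterministically in $2^{O(k)}n$ time. Already for $k=2$ this improves on the $O(n\log\log n)$ bound for minimum cut and shortest cycle [Łącki, Sankowski, ESA 2011]. We also prove that planar Minimum $k$-Cut with $k$ in the input has no polynomial-time algorithm unless FPT = W[1]. The algorithm combines a thin spanning tree with a dynamic program over a sequence of bounded-degree contractions.

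## 1 Introduction

What is the cheapest way to break an edge-weighted graph into $k$ pieces? If each piece must contain one of $k$ given terminals, this is Multiway Cut. If the pieces may be chosen freely, it is the following problem.

> **Minimum $k$-Cut**
> *Instance:* A graph $G$ on $n$ vertices, nonnegative edge weights $w$, and an integer $2\le k\le n$.
> *Question:* What is the least weight of an edge set whose removal leaves at least $k$ components?

Goldschmidt and Hochbaum [11] showed that this problem is NP-hard, but polynomial for every fixed $k$. It can be solved in roughly $n^k$ time [13], with recent improvements on simple and on sparse weighted graphs [19]. It is W[1]-hard with parameter $k$ [9].

**Planar graphs with terminals.** Planar Multiway Cut is well understood. Dahlhaus et al. [7] proved it NP-hard, and polynomial for a fixed number $t$ of terminals. Klein and Marx [17] reduced the time to $2^{O(t)}n^{O(\sqrt t)}$, and Marx [21] proved W[1]-hardness. Pandey and van Leeuwen [23] obtained $2^{O(f^2\log f)}n^{O(\sqrt f)}$ time when $f$ faces cover the terminals. Their result shows that the location of the terminals matters more than their number. We ask how much of the difficulty remains when the terminals are removed.

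**Planar graphs without terminals.** To our knowledge, three basic questions are open here.

1. *Is the problem fixed-parameter tractable in $k$?* Downey et al. [9] asked this for planar graphs. Kawarabayashi and Thorup [16] answered it for simple unweighted planar graphs, where an optimum has $O(k)$ edges. With weights, an optimum can have arbitrarily many edges, even for $k=2$.
2. *Can the case $k=2$ be solved in linear time?* This is the minimum cut problem, and by duality the shortest cycle problem. The $O(n\log^2 n)$ bound of Chalermsook et al. [4] was eventually improved to $O(n\log\log n)$ by Łącki and Sankowski [18]. Linear time is known for shortest cycles in unweighted graphs [5].
3. *Is the problem polynomial when $k$ is part of the input?* An approximation scheme is known [1].

### 1.1 Our contribution

We answer all three questions.

**Theorem 1.1.** *Minimum $k$-Cut on planar graphs with nonnegative edge weights can be solved deterministically in $2^{O(k)}n$ time.*

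**Corollary 1.2.** *A minimum cut and a shortest cycle of an undirected planar graph with nonnegative edge weights can be found deterministically in $O(n)$ time.*

The method also applies with terminals, whatever their number and location, if the optimum is not much heavier than a global minimum cut.

**Theorem 1.3.** *Multiway Cut on a connected planar graph with positive edge weights can be solved deterministically in $2^{O(\mathrm{OPT}/\lambda)}n$ time, where $\mathrm{OPT}$ is the optimum and $\lambda$ is the weight of a minimum cut.*

Finally, the dependence on $k$ in Theorem 1.1 cannot be made polynomial.

**Theorem 1.4.** *Unless FPT = W[1], Minimum $k$-Cut has no polynomial-time algorithm, even on simple, unweighted, $4$-regular planar graphs.*

Theorem 1.4 does not assert NP-hardness. It does not use the Exponential Time Hypothesis, whose refutation was recently announced (see [3]). The constants in Theorem 1.1 are very large, and we leave open the best dependence on $k$.

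### 1.2 Related Work

Our proofs build on the following ideas. Searching for cuts that cross a spanning tree few times is the method of Karger [15], extended to $k$-cuts by Thorup [25]. Our tree adapts the thin tree that Oveis Gharan and Saberi [22] constructed for the asymmetric travelling salesman problem. In particular, selecting the middle edges of long dual threads is their idea. Our version is weighted, runs in linear time, and needs no connectivity assumption.

We cluster the tree as in Frederickson's topology trees [10], while also bounding degrees in the graph. Dynamic programming over small connected sets in a sequence of merges comes from Guillemot and Marx [12] and from twin-width algorithms [2]. Using non-crossing partitions to obtain single-exponential time follows Dorn et al. [8].

The lower bound starts from Marx's Grid Tiling problem [20]. It replaces vertices by large grid-like blocks, in the spirit of Papadimitriou and Sideri [24].

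## 2 Overview

### 2.1 Previous Approaches

The algorithms for Planar Multiway Cut [17, 23] describe the dual of a solution by its branching points and the paths between them. Guessing the branching points on a separator puts the parameter in the exponent. The minimum cut algorithms [4, 18] recurse on separators and compute shortest paths, which costs more than linear time. We do neither.

### 2.2 Warm-up: Minimum Cut

We first find one spanning tree $T$ that every minimum cut crosses at most $20$ times (Section 4). After reducing the maximum degree to three, we contract the edges of $T$ one at a time. Planarity lets us order the contractions so that every intermediate graph has maximum degree at most $36$ (Section 5).

At every moment, a minimum cut splits at most $20$ of the contracted vertex sets. Each other set lies on one side of the cut and is described by one bit. We therefore keep a table for each connected group of at most $20$ sets, indexed by the bits of its neighbors. A contraction changes only a constant number of entries, however many edges the cut has.

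### 2.3 Towards the Final Results

For general $k$, the construction of $T$ also produces $n-1$ cuts, any $k-1$ of which together form a $k$-cut. Comparing these with the optimum shows that the optimum crosses $T$ at most $20(k-1)$ times. This is the one step that fails when terminals are prescribed. Section 6 gives the dynamic program with $k$ labels.

The lower bound (Section 7) uses $k$ itself to encode constraints. A single equation with coefficients of size $2^{O(K)}$ times a polynomial can force exactly one choice in each of $K$ gadgets. We encode Grid Tiling in this way as a cut problem with an exact weight, and then turn the weight into a number of components.

## 3 Preliminaries

**Graphs.** Input graphs are simple, but duals may have loops and parallel edges. We write $[k]=\{1,\dots,k\}$, and $\delta(X)$ for the set of edges with exactly one end in $X$. Numerical functions extend to sets by summation. Our algorithms access weights only by additions and comparisons, each at unit cost.

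**Labellings.** Let $R\subseteq V(G)$. A labelling $\varphi:V(G)\to[k]$ is *feasible* if $\varphi(R)=[k]$. Its *cut* $F(\varphi)$ consists of the edges whose ends have different labels, and its *cost* is $w(F(\varphi))$. Finding a cheapest feasible labelling is Minimum $k$-Cut when $R=V(G)$, and Multiway Cut when $|R|=k$. A labelling is *connected* if the vertices of each label induce a connected subgraph.

**Proposition 3.1.** *If $G$ is connected and has positive weights, then every cheapest feasible labelling is connected.*

*Proof.* Suppose that label $a$ induces a disconnected subgraph. Fix a vertex of $R$ with label $a$, and take a component of this subgraph that avoids it. All edges leaving the component are cut. Giving it the label of one of its neighbors preserves feasibility and lowers the cost. ∎

**Planar graphs.** A plane embedding can be found in linear time [14]. We identify the edges of a connected plane graph $G$ with those of its dual $G^*$. Every cycle of $G^*$ is a cut of $G$, and every cut $\delta(X)$ is an edge-disjoint union of cycles of $G^*$.

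The faces of a subgraph $D$ of $G^*$ partition $V(G)$, and we identify a face with the set of vertices in it. For a face $A$, the set $\delta(A)$ consists of the edges of $D$ that have $A$ on exactly one side.

**Non-crossing partitions.** A partition of $[r]$ is *non-crossing* if there are no $a<b<c<d$ with $a,c$ in one block and $b,d$ in another. There are at most $4^r$ such partitions, and they can be listed in $2^{O(r)}$ time.

## 4 Threads and a Thin Tree

In this section, $G$ is a connected plane graph with positive weights and $n\ge2$ vertices.

### 4.1 Construction

**Definition 4.1.** Let $D$ be a connected subgraph of $G^*$ with minimum degree at least two. Its *branch vertices* are its vertices of degree at least three. If $D$ is a cycle, one arbitrary vertex is declared a branch vertex. A *thread* is a path, whose ends may coincide, that joins branch vertices and has no branch vertex in its interior.

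The threads partition the edges of $D$, and all edges of a thread have the same faces on their two sides.

Start with $D=G^*$, which has $n$ faces. For $i=1,\dots,n-1$, perform the following round.

1. While $D$ has a vertex of degree one, delete it and its edge.
2. Choose a face $A_i$ whose boundary walk consists of at most five threads.
3. Among those of its threads that have a different face on the other side, choose a heaviest one, $E_i$. Let $B_i$ be that other face.
4. Choose a weighted median $e_i$ of $E_i$. That is, the two subpaths from $e_i$ to the ends of $E_i$, both including $e_i$, each weigh at least $w(E_i)/2$.
5. Delete the edges and interior vertices of $E_i$. This replaces the faces $A_i$ and $B_i$ by $A_i\cup B_i$.

Let $T=\{e_1,\dots,e_{n-1}\}$.

**Lemma 4.2.** *The procedure is well defined and takes $O(n)$ time. The set $T$ is a spanning tree of $G$, the edge sets $E_i$ are pairwise disjoint, and $w(\delta(A_i))\le 5w(E_i)$.*

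*Proof.* The graph $D$ stays connected, because a thread between two distinct faces lies on a cycle. In each round it has at least two faces, so after step 1 it has minimum degree at least two.

If $D$ is a cycle, step 2 is trivial. Otherwise, suppose that $D$ has $v$ branch vertices, $e$ threads and $f$ faces. Then $3v\le 2e$ and $v-e+f=2$, so $2e\le 6f-12$. Hence a face as in step 2 exists.

The cut $\delta(A_i)$ is nonempty and is a union of at most five threads. This justifies step 3 and gives the inequality. Since $e_i$ joins $A_i$ to $B_i$, induction shows that every face is spanned by a tree of selected edges. Thus $T$ is a spanning tree. The sets $E_i$ are disjoint because each is deleted when it is chosen.

For the running time, maintain both $D$ and the plane graph whose edges are its threads. For each thread, store its weight, its end edges and the face on each side. For each face, store the number of threads in its boundary walk, and keep a list of the faces for which this number is at most five.

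Steps 2 and 3 take constant time. So does merging $A_i$ into $B_i$, as at most five sides need renaming. Finding the median of a thread and deleting it, or deleting a pendant thread, takes time proportional to the number of deleted edges. Joining two threads at a vertex of degree two takes constant time and reduces the number of threads. Each of these operations affects at most two faces. Since $G^*$ has $O(n)$ edges, the total time is $O(n)$. ∎

**Lemma 4.3.** *For every $I\subseteq[n-1]$, removing $\bigcup_{i\in I}\delta(A_i)$ from $G$ leaves at least $|I|+1$ components.*

*Proof.* Give each face a representative. Initially this is its only vertex, and $A_i\cup B_i$ inherits the representative of $B_i$. Let $a_i$ be the representative of $A_i$, and let $a_n$ be that of the final face.

If $i<j$, then in round $i$ the vertex $a_j$ represents a face other than $A_i$. Hence $\delta(A_i)$ separates $a_i$ from $a_j$. The vertices $a_i$ with $i\in I\cup\{n\}$ are therefore pairwise separated. ∎

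### 4.2 Crossings

We say that an edge set $F$ *pays for* $e_i$ if $w(F\cap E_i)\ge w(E_i)/2$.

**Lemma 4.4.** *Every cycle $C$ of $G^*$ pays for at least half of the edges of $T\cap C$.*

*Proof.* We may assume that $T\cap C\neq\emptyset$. Suppose first that $|T\cap C|=1$, and consider the first deletion that removes an edge of $C$. Just before it, $C\subseteq D$, so it is not the deletion of a pendant edge. It thus removes a thread $E_h$. A cycle of $D$ that contains an edge of a thread contains the whole thread. Hence $e_h$ is the unique edge of $T\cap C$, and $C$ pays for it.

Now let $|T\cap C|\ge2$. It suffices to show that $C$ pays for one of any two cyclically consecutive edges $e_i,e_j$ of $T\cap C$. Let $P$ be an arc of $C$ that starts with $e_i$, ends with $e_j$, and contains no other edge of $T$. Consider the first deletion that removes an edge of $P$. Just before it, $P\subseteq D$.

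This deletion does not occur in step 1. Indeed, $e_i$ and $e_j$ are removed in step 5, and both ends of every other edge of $P$ have degree at least two. So it removes a thread $E_h$, whose interior vertices have degree two in $D$.

If $h\notin\{i,j\}$, then $E_h$ contains an edge of $P$ but neither end edge of $P$. Then $P$ contains all of $E_h$, including $e_h$, which is impossible. So assume by symmetry that $h=i$. As $e_j\notin E_i$, the arc $P$ follows $E_i$ from $e_i$ to one of its ends. By the choice of the median, $C$ pays for $e_i$. ∎

**Lemma 4.5.** *Let $F$ be the cut of a labelling of $G$, and let $\lambda$ be the weight of a minimum cut.*

*(a) $|T\cap F|\le 20\,w(F)/\lambda$.*

*(b) If $F$ is a minimum $k$-cut, then $|T\cap F|\le 20(k-1)$.*

*Proof.* Let $I$ be the set of indices $i$ such that $e_i\in F$ and $F$ pays for $e_i$. If $X$ is the set of vertices with a given label, then $\delta(X)\subseteq F$ is an edge-disjoint union of cycles of $G^*$. By Lemma 4.4, at least half of the edges of $T\cap\delta(X)$ have their index in $I$. Every edge of $F$ lies in exactly two of these cuts, so $|T\cap F|\le2|I|$. By Lemma 4.2,
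$$\sum_{i\in I}w(\delta(A_i))\le 5\sum_{i\in I}w(E_i)\le 10\sum_{i\in I}w(F\cap E_i)\le 10\,w(F).$$

Every term on the left is at least $\lambda$, which gives (a). If $|I|>10(k-1)$, then the $k-1$ smallest terms sum to less than $w(F)$. By Lemma 4.3, they give a $k$-cut cheaper than $F$. This proves (b). ∎

## 5 Merge Sequences

In Sections 5 and 6, $G$ is a plane graph of maximum degree three with $n\ge2$ vertices, and $T$ is any spanning tree of $G$.

The members of a partition $\mathcal P$ of $V(G)$ are called *classes*. The *quotient* $G/\mathcal P$ is the simple graph on the classes in which $A$ and $B$ are adjacent if an edge of $G$ joins them. The weight of $AB$ is the total weight of these edges.

**Definition 5.1.** A *merge sequence* is a sequence of partitions that starts with the singletons, ends with $\{V(G)\}$, and unites two classes in each step. We require that every class induces a subtree of $T$ and that every quotient has maximum degree at most $36$.

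**Lemma 5.2.** *A merge sequence exists. It can be computed in $O(n)$ time while maintaining the weighted quotient.*

*Proof.* We maintain the additional invariant that the tree $T/\mathcal P$ has maximum degree at most three. Call an edge $AB$ of this tree *eligible* if $A$ or $B$ has degree at most two in it. Call it *good* if, moreover, the degrees of $A$ and $B$ in $G/\mathcal P$ sum to at most $36$. Uniting the ends of a good edge preserves all requirements, since no other class gains a neighbor.

Suppose that there are $N\ge2$ classes. The tree $T/\mathcal P$ has at most $(N-2)/2$ nodes of degree three, and the ineligible edges form a forest on them. So at least $N/2$ edges are eligible.

The quotient $G/\mathcal P$ is a simple minor of $G$, so its degrees sum to less than $6N$. Each class lies on at most three eligible edges. Summing the degrees of both ends over all eligible edges therefore gives less than $18N$. Hence a good edge exists.

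As all degrees are bounded, the weighted quotient and the list of good edges can be updated in constant time per merge. ∎

## 6 Algorithm Using a Merge Sequence

Fix $R\subseteq V(G)$ and integers $k\ge2$ and $s\ge k-1$. A *target* is a feasible connected labelling that cuts at most $s$ edges of $T$.

**Lemma 6.1.** *There is a $2^{O(s)}n$-time algorithm that returns a feasible labelling or nothing. If a target exists, it returns a labelling that costs no more than any target.*

The rest of this section proves the lemma.

### 6.1 Words

The plane tree $T$ has a single face. Let $v_1,\dots,v_{2n-2}$ be the vertices along its boundary walk, which traverses every edge of $T$ twice. A target $\varphi$ divides the positions $1,\dots,2n-2$ into $r\le2s+1$ maximal intervals of constant label, called *runs*. The labels $a_1,\dots,a_r$ of the runs form the *word* of $\varphi$.

**Lemma 6.2.** *In $2^{O(s)}$ time one can list a family of words that contains the word of every target, up to renaming the labels.*

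*Proof.* Fix a target with cut $F$. We define two partitions of its runs.

Each run stays in one component of $T-F$, and $\pi_1$ groups the runs by these components. Two distinct components are separated by an edge of $T$, and the positions on either side of this edge form a cyclic interval. Hence $\pi_1$ is non-crossing.

The face of $T$ is a disk on the sphere, and the edges outside $T$ are disjoint chords of this disk. Each chord joins two positions of the walk. Join two runs if a chord outside $F$ joins them, and let $\pi_2$ be the partition into connected components. The runs are disjoint boundary arcs and the chords do not cross, so $\pi_2$ is non-crossing.

As the target is connected, two runs have the same label if and only if they lie in the same block of the finest common coarsening of $\pi_1$ and $\pi_2$. So we enumerate all $r\le2s+1$ and all pairs of non-crossing partitions of $[r]$. Whenever the coarsening has $k$ blocks, we number the blocks arbitrarily and output the resulting word. ∎

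We run the dynamic program below once for each listed word and return the cheapest result. Fix a word $a_1,\dots,a_r$.

Order the classes of a partition by the first position at which the walk visits them. Let $X_1,\dots,X_\ell$ be some of the classes, in this order. An assignment $\psi$ of labels to them is *admissible* if there are indices $i_1\le\dots\le i_\ell$ with $\psi(X_j)=a_{i_j}$ for all $j$. There are at most $2^{\ell+r}$ such index sequences. If a target with the fixed word is constant on each $X_j$, then the assignment it induces is admissible.

### 6.2 Dynamic Program

Consider a partition $\mathcal P$ of the merge sequence. For a set $S$ of classes, let $V(S)$ be their union, and let $N(S)$ be the set of classes outside $S$ with a neighbor in $S$.

**Definition 6.3.** A *state* is a triple $(S,\psi,L)$ in which:

- $S$ is a nonempty set of at most $s$ classes that is connected in $G/\mathcal P$;
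- $\psi:N(S)\to[k]$ is admissible;
- $L\subseteq[k]$.

A *realization* of the state is a labelling of $V(S)$ that uses exactly the labels of $L$ on $R\cap V(S)$. Its *cost* is the weight of the cut edges with at least one end in $V(S)$, where the classes of $N(S)$ are labelled by $\psi$.

We maintain a value for every state. A triple that is not a state has value $\infty$.

**Base case.** For the partition into singletons, all values are $\infty$.

**Inductive case.** Suppose that $A$ and $B$ are merged into $C$. We compute the value of a state $(S,\psi,L)$ of the new partition as follows.

1. If $C\notin S\cup N(S)$, the value is unchanged.
2. If $C\in N(S)$, we copy the old value for $S$ and $L$ in which those of $A,B$ that are adjacent to $S$ have label $\psi(C)$, and the other neighbors are labelled by $\psi$.
3. If $C\in S$, let $S'=(S\setminus\{C\})\cup\{A,B\}$. Choose $Z\subseteq\{A,B\}$ and labels $\zeta:Z\to[k]$. Let $S_1,\dots,S_c$ be the components of $S'\setminus Z$ in the old quotient. Their neighbors lie in $Z\cup N(S)$, so $\psi$ and $\zeta$ give an assignment $\psi_j$ on each $N(S_j)$. Choose $L_1,\dots,L_c\subseteq[k]$ such that
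$$L=L_1\cup\dots\cup L_c\cup\{\zeta(X):X\in Z,\ X\cap R\ne\emptyset\}.$$
Sum the old values of the triples $(S_j,\psi_j,L_j)$. Add the weight of every old quotient edge that has one end in $Z$, the other end in $Z\cup N(S)$, and different labels at its ends. The new value is the minimum of this sum over all choices.

**Proposition 6.4.** *Every finite value is the cost of a realization.*

*Proof.* We use induction. In cases 1 and 2, the old realization is still a realization and has the same cost.

In case 3, combine the realizations for the sets $S_j$ with the constant labels $\zeta$. The labels used on $R$ are exactly those of $L$. An edge with an end in $V(S)$ is of exactly one of three kinds: it touches exactly one $V(S_j)$, it lies inside a class of $Z$, or it joins a class of $Z$ to another class of $Z\cup N(S)$. Edges of the second kind are not cut. The sum counts each cut edge of the other kinds once. ∎

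Let $\varphi$ be a target with the fixed word. A class is *split* if $\varphi$ is not constant on it. Every split class contains a cut edge of $T$, so each partition has at most $s$ split classes. Thus every component $S$ of the subgraph of $G/\mathcal P$ induced by the split classes determines a state, with $\psi$ and $L$ read off from $\varphi$.

**Proposition 6.5.** *The value of each such state is at most the cost of the realization $\varphi|_{V(S)}$.*

*Proof.* Initially no class is split. Consider a merge and a component $S$ of split classes after it.

If $C\notin S$, then $S$ was also such a component before the merge. Indeed, if $C\in N(S)$, then $C$ is not split, so $A$ and $B$ are not split and have the same label. The claim follows by induction.

If $C\in S$, let $Z$ consist of those of $A,B$ that are not split, and read off $\zeta$ and the sets $L_j$ from $\varphi$. Each $S_j$ is a component of the split classes of the old partition. By induction and the classification of edges in the previous proof, the sum for this choice is at most the cost of $\varphi|_{V(S)}$. ∎

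*Proof of Lemma 6.1.* We output the realization of the final state $(\{V(G)\},\emptyset,[k])$ if its value is finite. It is feasible by Proposition 6.4. Every target splits $V(G)$, so Lemma 6.2 and Proposition 6.5 give the bound on the cost.

For the running time, a connected set of at most $s$ classes containing a given class is the set visited by a walk of at most $2s$ steps from that class. There are at most $37^{2s}$ such walks. Since $|N(S)|\le36s$, $r\le2s+1$ and $k\le s+1$, each class belongs to the set $S$ of only $2^{O(s)}$ states. We store these states in a list at the class and look values up by scanning the list.

A merge affects only states in which $S$ contains $C$ or one of its at most $36$ neighbors. In case 3, the set $S'$ is connected, so $c\le72$ and there are $2^{O(k)}$ choices. Hence each merge takes $2^{O(s)}$ time. There are $n-1$ merges and $2^{O(s)}$ words.

Back-pointers recover the labelling within the same bound. The classes that the traceback places in the sets $Z$ partition $V(G)$, so each vertex is labelled once. ∎

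## 7 Towards the Lower Bound

An instance of Grid Tiling consists of integers $\kappa\ge2$ and $N$, and a set $S_z\subseteq[N]^2$ for every vertex $z$ of the $\kappa\times\kappa$ grid $H$. A solution picks an element of each $S_z$ such that vertical neighbors agree in the first coordinate and horizontal neighbors agree in the second. Deciding whether a solution exists is W[1]-hard with parameter $\kappa$ (see [20] and [6, Chapter 14]).

### 7.1 Rays and Markers

**Definition 7.1.** An *exact-weight instance* $(J,\omega,W,B)$ consists of a simple plane graph $J$, positive integer vertex weights $\omega$, and integers $W\ge1$ and $0\le B\le|E(J)|$, with all numbers written in unary. It is *positive* if some $X\subseteq V(J)$ has $\omega(X)=W$ and $|\delta_J(X)|\le B$.

**Lemma 7.2.** *Given a Grid Tiling instance, one can compute in $2^{O(\kappa^2)}N^{O(1)}$ time a list of exact-weight instances, one of which is positive if and only if the Grid Tiling instance has a solution.*

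*Proof.* Put $M=N^4$. For an edge $e=zz'$ of $H$, list the pairs in $S_z\times S_{z'}$ that agree in the required coordinate. Number them with distinct integers from $[M]$, called the *values* of $e$.

An *angle* is a triple $(e,z,e')$ in which $e'$ follows $e$ clockwise around $z$. A value of $e$ and a value of $e'$ *agree* at this angle if they use the same element of $S_z$. A solution exists if and only if the edges can be given values that agree at all angles.

**The digraph.** Draw a small disk around each $z$. For each edge $e$ at $z$, draw two *rays* from $z$ to the boundary of the disk, one just before $e$ and one just after it. The rays divide the disk into sectors, which belong alternately to an edge and to an angle. Place vertices $\rho(1),\dots,\rho(M)$ outwards along each ray $\rho$.

Consider a sector bounded by $\rho$ and $\rho'$, in clockwise order. If it belongs to an angle, fill it with vertices $(a,b)\in[M]^2$. If it belongs to an edge, use only those with $a+b\le M+1$. Add arcs from $(a,b)$ to $(a-1,b)$ and to $(a,b-1)$, where $(a,0)$ means $\rho(a)$ and $(0,b)$ means $\rho'(b)$.

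Each sector holds a piece of a grid, so this is a plane drawing. The vertex $(a,b)$ reaches exactly the first $a$ vertices of $\rho$ and the first $b$ vertices of $\rho'$. In an edge sector, we draw the vertices with $a+b=M+1$ on the boundary of the disk.

Next we add one group of vertices, called *markers*, for each edge and each angle.

- For an edge $e$, fix an order $z,z'$ of its ends. For each value $j$, add a marker with an arc to $(j,M+1-j)$ in the sector of $e$ at $z$, and an arc to $(M+1-j,j)$ in its sector at $z'$. These paths run in parallel along $e$, because the two sectors face each other in opposite clockwise orders. On each of the four rays $\rho$ bordering these sectors, the marker reaches the first $r_\rho(j)$ vertices, where $r_\rho$ is one of the injective maps $j\mapsto j$ and $j\mapsto M+1-j$.
- For an angle $(e,z,e')$ bounded by $\rho$ and $\rho'$, add a marker for each agreeing pair of values $(j,j')$. It has a single arc, to the vertex $(r_\rho(j),r_{\rho'}(j'))$ of the sector.

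The underlying graph $J$ is simple and plane. There are $K=3|E(H)|\le6\kappa^2$ groups, which we number from $0$ to $K-1$.

**Consistency.** A vertex set is *closed* if no arc leaves it. Let $f_0$ be $2$ on ray vertices. On a marker, let it be minus the number of ray vertices that the marker reaches. Elsewhere let it be $0$.

Suppose that $X$ is closed and contains exactly one marker from each group. Each ray $\rho$ is reached by one edge marker and one angle marker of $X$, in prefixes of some lengths $x_\rho$ and $x'_\rho$. Then
$$f_0(X)=\sum_\rho\bigl(2|X\cap\rho|-x_\rho-x'_\rho\bigr)\ \ge\ \sum_\rho|x_\rho-x'_\rho|.$$
Equality holds if $X$ consists of its markers and the vertices they reach. Since each $r_\rho$ is injective, the right side vanishes exactly when every angle marker matches the markers of its two edges. Hence a solution exists if and only if some closed set $X$ has one marker from each group and $f_0(X)=0$.

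**Counters.** Let $f_1=2^i$ and $f_2=1$ on the markers of group $i$, and let both be $0$ on all other vertices. A sum of $K$ powers of two has $K$ ones in binary only if no carry occurs. Thus $X$ has exactly one marker from each group if and only if $f_1(X)=2^K-1$ and $f_2(X)=K$.

Let $f_3$ be in-degree minus out-degree. Then $|\delta_J(X)|$ equals $f_3(X)$ plus twice the number of arcs leaving $X$. So $X$ is closed if and only if $|\delta_J(X)|\le f_3(X)$, and then equality holds. Finally, let $f_4=1$ everywhere.

For each $B\in\{0,\dots,|E(J)|\}$ and each $\nu\in[|V(J)|]$, put
$$(y_0,\dots,y_4)=(0,\ 2^K-1,\ K,\ B,\ \nu).$$
Choose an integer $\sigma=2^{O(\kappa^2)}N^{O(1)}$ that bounds every $y_i$ and every sum $\sum_v|f_i(v)|$. Let $\Lambda=2\sigma+1$, and output $(J,\omega,W,B)$ with
$$\omega(v)=\sum_{i=0}^4\Lambda^if_i(v),\qquad W=\sum_{i=0}^4\Lambda^iy_i.$$

The weights are positive because $\sigma(1+\Lambda+\Lambda^2+\Lambda^3)<\Lambda^4$. Since $|f_i(X)-y_i|<\Lambda$, repeated reduction modulo $\Lambda$ shows that $\omega(X)=W$ if and only if $f_i(X)=y_i$ for all $i$. So some listed instance is positive exactly when a closed set with one marker per group and $f_0(X)=0$ exists. ∎

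### 7.2 Cylinders

Let $(J,\omega,W,B)$ be an exact-weight instance with $p$ vertices and $m$ edges. We assume that $W<\omega(V(J))$, as other instances are trivial. Put
$$q=2p+1,\qquad \beta=2qm+4p,\qquad h=6\beta.$$

For $v\in V(J)$, the *cylinder* $C_v$ has the vertices $(i,j)$ with $i\in[h]$ and $j\in\mathbb Z_{h\omega(v)}$. For $i<h$, join $(i,j)$ to $(i+1,j)$ and to $(i+1,j+1)$. For $i\in\{1,h\}$, also join $(i,j)$ to $(i,j+1)$. This is a simple $4$-regular planar graph on $h^2\omega(v)$ vertices.

The edges between layers $i$ and $i+1$ form a cycle, called a *ring*. The path $(1,j),\dots,(h,j)$ is a *column*. The rings are edge-disjoint, the columns are vertex-disjoint, and each ring shares exactly two vertices with each column.

Draw $C_v$ in a small disk around $v$, with layer $1$ on the boundary. Along each edge $uv$ of $J$, draw $q$ disjoint narrow bands, each joining a layer-$1$ edge of $C_u$ to a layer-$1$ edge of $C_v$. Since $h\ge2qm$, all these layer-$1$ edges can be chosen vertex-disjoint. For each band, delete its two layer-$1$ edges and add its two long sides as new edges, called *links*.

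The resulting graph $G$ is simple, planar and $4$-regular, and contains all rings and columns. Let $n=|V(G)|$ and $k=n-h^2W+1$.

**Definition 7.3.** A set $P\subseteq V(G)$ is *cheap* if $|\delta(P)|\le h-2$. In that case, every cylinder has a ring and a column with no edge in $\delta(P)$. As every ring meets every column, all uncut rings and columns of a cylinder lie on the same side. We say that $P$ *owns* $v$ if those of $C_v$ lie in $P$.

Two disjoint cheap sets cannot own the same vertex, again because rings meet columns.

**Lemma 7.4.** *Let $P$ be cheap.*

*(a) The set $P$ differs in at most $2|\delta(P)|^2$ vertices from the union of the cylinders of the vertices it owns.*

*(b) If $P$ owns no vertex and $|P|\ge2$, then $|\delta(P)|\ge6$.*

*Proof.* (a) A vertex in the symmetric difference lies on a cut ring and on a cut column. There are at most $|\delta(P)|$ of each.

(b) Let $Y=P\cap V(C_v)$, and consider $C_v$ before any edges are deleted. Some column avoids $Y$. Direct the column edges towards decreasing $i$, and all other edges from column $j$ to column $j+1$. Every vertex has out-degree two, and $Y$ induces an acyclic digraph. If $|Y|\ge2$, the last two vertices of $Y$ in a topological order have at most one outgoing arc within $Y$ in total. So $Y$ spans at most $2|Y|-3$ edges, and $|\delta_{C_v}(Y)|\ge6$.

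If $P$ lies in one cylinder, it also spans at most $2|P|-3$ edges of $G$, and $4$-regularity gives the claim.

Otherwise, it suffices to show that for each nonempty $Y$, at least three edges of $\delta_{C_v}(Y)$ remain in $G$. If $|Y|=1$, at most one of its four edges was deleted. For $|Y|\ge2$, note that a deleted edge $(1,j)(1,j+1)$ forms a triangle with $(2,j+1)$. These triangles are edge-disjoint, each has one deleted edge, and a cut contains zero or two edges of each. So at least half of $\delta_{C_v}(Y)$ remains. ∎

**Lemma 7.5.** *The instance $(J,\omega,W,B)$ is positive if and only if $G$ has a $k$-cut with at most $2k+qB$ edges.*

*Proof.* A partition of $V(G)$ into $k$ nonempty parts cuts $\frac12\sum_P|\delta(P)|$ edges. It therefore meets the bound if and only if
$$\sum_P\bigl(|\delta(P)|-4\bigr)\le 2qB.\tag{1}$$

Suppose that $\omega(X)=W$ and $|\delta_J(X)|\le B$. Take the union of the cylinders of $X$ as one part, and make all other vertices singletons. This gives $k$ parts. The first has at most $2qB$ boundary edges, and singletons contribute $0$, so (1) holds.

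Conversely, take a partition that satisfies (1). Call a cheap part an *owner* if it owns some vertex. There are at most $p$ owners, and each contributes at least $-4$ to (1). Singletons contribute $0$, and all other cheap parts contribute at least $2$ by Lemma 7.4(b). A part that is not cheap would contribute at least $h-5>\beta\ge2qB+4p$, which is impossible. So all parts are cheap, and
$$\sum_{P\text{ owner}}|\delta(P)|\le2qB+4p\le\beta.\tag{2}$$

The non-singleton parts that are not owners contribute at most $\beta$ in total. Each of them satisfies $|\delta(P)|\le3(|\delta(P)|-4)$. Consequently, there are at most $p+\beta/2\le\beta$ non-singleton parts altogether, and their boundary sizes sum to at most $4\beta$.

Let $X$ be the set of owned vertices. Consider an edge $uv$ of $J$ with $u\in X$ and $v\notin X$, and let $P$ own $u$. Each of the $2q$ links between $C_u$ and $C_v$, together with the columns at its ends, forms a path with a vertex in $P$ and a vertex outside $P$. Different links give disjoint paths. By (2), $2q|\delta_J(X)|\le2qB+4p$. As $q>2p$, this gives $|\delta_J(X)|\le B$.

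Finally, $\sum_P(|P|-1)=n-k=h^2W-1$, and only non-singleton parts contribute to this sum. By Lemma 7.4(a),
$$\bigl|h^2W-h^2\omega(X)\bigr|\le2(4\beta)^2+\beta+1<36\beta^2=h^2.$$
Hence $\omega(X)=W$. ∎

## 8 Proofs of the Main Theorems

We first remove the degree restriction from Lemma 6.1. Let $G$ be a connected plane graph with positive weights, let $R\subseteq V(G)$, and let $T$ be the tree of Lemma 4.2.

Replace each vertex of degree $d\ge4$ by a path on $d$ vertices, and attach its edges to the path in their cyclic order. Give each path edge a weight larger than $w(E(G))$, and add it to $T$. Keep one copy of each vertex of $R$ in $R$. The new graph $G'$ is plane, has maximum degree three, and has $O(n)$ vertices.

A connected feasible labelling of $G$ lifts to one of $G'$ with the same cut. A feasible labelling of $G'$ either cuts a path edge, and then costs more than every labelling of $G$, or is the lift of a feasible labelling of $G$. By Proposition 3.1, we obtain the following.

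> $(\ast)$ If a cheapest feasible labelling of $G$ cuts at most $s$ edges of $T$, then Lemma 6.1 applied to $G'$ finds a cheapest feasible labelling of $G$ in $2^{O(s)}n$ time.

*Proof of Theorem 1.1.* Remove all edges of weight zero, and let $c$ be the number of remaining components. If $c\ge k$, we are done. Otherwise, choose one vertex in each component and identify these vertices. The graph stays simple and planar and becomes connected. For every edge set, the identification lowers the number of components left by its removal by exactly $c-1$. We may thus replace $k$ by $k-c+1$ and assume that $G$ is connected with positive weights.

By Lemma 4.5(b), we can apply $(\ast)$ with $R=V(G)$ and $s=20(k-1)$. ∎

*Proof of Corollary 1.2.* Minimum cut is the case $k=2$. For a shortest cycle, treat separately each component that contains a cycle. Take its dual, discard loops, merge parallel edges by adding their weights, and compute a minimum cut. This cut is a nonempty edge-disjoint union of cycles of the component, and every cycle is a cut of the dual. So any cycle in the union is a shortest one. ∎

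*Proof of Theorem 1.3.* Let $R$ be the terminal set and $k=|R|\ge2$. Compute $\lambda$ by Corollary 1.2. Run Lemma 6.1 on $G'$ for $s=k-1,k,k+1,\dots$, and stop as soon as the returned labelling has a cost $c$ with $20c\le s\lambda$.

When we stop, $s\ge20\,\mathrm{OPT}/\lambda$, because $c\ge\mathrm{OPT}$. So the labelling is optimal by Lemma 4.5(a) and $(\ast)$. For the same reason, we stop at $s=\lceil20\,\mathrm{OPT}/\lambda\rceil$. This value is at least $k-1$, since an optimum cuts at least $k-1$ edges of $T$. The running times sum to $2^{O(\mathrm{OPT}/\lambda)}n$. ∎

*Proof of Theorem 1.4.* Lemmas 7.2 and 7.5 reduce Grid Tiling, in $2^{O(\kappa^2)}N^{O(1)}$ time, to a list of Minimum $k$-Cut instances on simple, unweighted, $4$-regular planar graphs. A polynomial-time algorithm for these instances would solve Grid Tiling in $2^{O(\kappa^2)}N^{O(1)}$ time, and hence imply FPT = W[1]. ∎

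## References

1. M. Bateni, A. Farhadi, M. Hajiaghayi. Polynomial-time approximation scheme for minimum $k$-cut in planar and minor-free graphs. SODA 2019.
2. É. Bonnet, C. Geniet, E. J. Kim, S. Thomassé, R. Watrigant. Twin-width III: Max independent set, min dominating set, and coloring. ICALP 2021.
3. J. Brunner, E. D. Demaine, F. Frei, T. Gomez, M. Hecher, J. Li, J. Lynch (MIT Hardness Group). ETH is dead, long live SH. arXiv:2611.02650.
4. P. Chalermsook, J. Fakcharoenphol, D. Nanongkai. A deterministic near-linear time algorithm for finding minimum cuts in planar graphs. SODA 2004.
5. H.-C. Chang, H.-I. Lu. Computing the girth of a planar graph in linear time. SIAM J. Comput., 2013.
6. M. Cygan et al. *Parameterized Algorithms*. Springer, 2015.
7. E. Dahlhaus, D. S. Johnson, C. H. Papadimitriou, P. D. Seymour, M. Yannakakis. The complexity of multiterminal cuts. SIAM J. Comput., 1994.
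8. F. Dorn, E. Penninkx, H. L. Bodlaender, F. V. Fomin. Efficient exact algorithms on planar graphs: Exploiting sphere cut decompositions. Algorithmica, 2010.
9. R. G. Downey, V. Estivill-Castro, M. R. Fellows, E. Prieto, F. A. Rosamond. Cutting up is hard to do: The parameterised complexity of $k$-cut and related problems. ENTCS, 2003.
10. G. N. Frederickson. Data structures for on-line updating of minimum spanning trees, with applications. SIAM J. Comput., 1985.
11. O. Goldschmidt, D. S. Hochbaum. A polynomial algorithm for the $k$-cut problem for fixed $k$. Math. Oper. Res., 1994.
12. S. Guillemot, D. Marx. Finding small patterns in permutations in linear time. SODA 2014.
13. A. Gupta, D. G. Harris, E. Lee, J. Li. Optimal bounds for the $k$-cut problem. J. ACM, 2022.
14. J. Hopcroft, R. Tarjan. Efficient planarity testing. J. ACM, 1974.
15. D. R. Karger. Minimum cuts in near-linear time. J. ACM, 2000.
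16. K. Kawarabayashi, M. Thorup. Minimum $k$-way cut of bounded size is fixed-parameter tractable. FOCS 2011.
17. P. N. Klein, D. Marx. Solving planar $k$-terminal cut in $O(n^{c\sqrt k})$ time. ICALP 2012.
18. J. Łącki, P. Sankowski. Min-cuts and shortest cycles in planar graphs in $O(n\log\log n)$ time. ESA 2011.
19. J. Li, T. Vaughn. Faster minimum $k$-cut I: Simple and sparse weighted graphs. arXiv:2609.27781.
20. D. Marx. On the optimality of planar and geometric approximation schemes. FOCS 2007.
21. D. Marx. A tight lower bound for planar multiway cut with fixed number of terminals. ICALP 2012.
22. S. Oveis Gharan, A. Saberi. The asymmetric traveling salesman problem on graphs with bounded genus. SODA 2011.
23. S. Pandey, E. J. van Leeuwen. Planar multiway cut with terminals on few faces. arXiv:2506.23399.
24. C. H. Papadimitriou, M. Sideri. The bisection width of grid graphs. Math. Systems Theory, 1996.
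25. M. Thorup. Minimum $k$-way cuts via deterministic greedy tree packing. STOC 2008.
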